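\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}
\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
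\newcommand{\cR}{\mathcal R}
\newcommand{\fM}{\mathfrak M}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\pt}{\mathsf p}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{R\mathcal{H}om_\pi}
\newcommand{\msub}{\mu_{\mathrm{sub}}}
\newcommand{\mquo}{\mu_{\mathrm{quo}}}

\begin{document}

\title{A closed flop formula for Donaldson-Thomas invariants of all ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} For an arbitrary flop of nonsingular projective $3$-folds, we show that the full descendant Donaldson-Thomas potentials of the two sides agree after an explicit change of variables, built from the Gopakumar-Vafa invariants of the flopping curves. The formula holds in every rank, including rank zero, under coprimality and vanishing conditions which provide a virtual class. The $3$-folds need not be Calabi-Yau. In rank one no condition is needed. There the formula contains a conjecture of Ke, and we lift it to an identity of virtual cycles modulo rational equivalence.

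{\bf MR(2020) Subject Classification:} 14N35, 14D20, 14E30

\tableofcontents

\section{Introduction}

Donaldson-Thomas invariants are integrals over the virtual classes of moduli spaces of stable sheaves on a nonsingular projective $3$-fold \cite{Th}. In rank one they count curves, and they are defined on every $3$-fold \cite{MNOP}. In other ranks they are defined when the third obstruction group vanishes, as it does for Calabi-Yau and Fano $3$-folds. Outside the Calabi-Yau case the virtual dimension can be positive, and the theory consists of integrals of descendant insertions.

Birational minimal models are connected by flops, so one would like to know how these integrals change under a flop. The corresponding question in Gromov-Witten theory was answered by Li and Ruan \cite{LR}. For ideal sheaves, Hu and Li \cite{HL} treated flops of $(-1,-1)$-curves. Ke \cite{Ke} extended their result to disjoint unions of $(-2)$-curves, for insertions supported away from these curves, and conjectured that his formulae hold for every flop. On Calabi-Yau $3$-folds, general flops were treated by Toda \cite{T1} and Calabrese \cite{Ca} for ideal sheaves, and by Toda \cite{T2} for sheaves of dimension two. Those proofs use weighted Euler characteristics, which are not available in positive virtual dimension. For stable pairs with primary insertions and nef anticanonical class, one can also combine \cite{LR} with Pardon's proof of the GW/PT correspondence \cite{Pa}.

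In this paper we prove a closed formula which covers all flops, all ranks and all descendant insertions.

Throughout, $f:X\dashrightarrow X'$ is a flop of nonsingular complex projective $3$-folds, with contractions $p:X\to Y$ and $p':X'\to Y$ onto a projective variety. The center $C$ of $f$ is the exceptional curve of $p$. It may be reducible or disconnected. We identify $X^\circ=X\setminus C$ with its images in $Y$ and $X'$. As in \cite{Ke}, moving cycles into $X^\circ$ gives an isomorphism $\cF:H_2(X,\bZ)\to H_2(X',\bZ)$, and $Cen(f)\subset H_2(X,\bZ)$ is spanned by the components of $C$. We also write $\cF$ for the transport of cohomology classes supported in $X^\circ$. A neighborhood of $C$ can be deformed so that $C$ breaks into finitely many disjoint $(-1,-1)$-curves \cite{BKL,NW}. The Gopakumar-Vafa invariant $n_\beta$ is the number of these curves of class $\beta\in Cen(f)$.

Let $H$ be an ample line bundle on $Y$, pulled back to $X$ and $X'$. We consider sheaves $E$ on $X$ of a fixed \emph{type}
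\[
\rk E=r\geqslant0,\qquad \det E\cong L,\qquad H\cdot c_2(E)=d,
\]
where $L\cdot H^2>0$ if $r=0$. We call $E$ \emph{stable} if it is pure and $p_*E$ is Gieseker stable with respect to $H$. If $r>0$ is coprime to $L\cdot H^2$, this is slope stability of $E$ with respect to $H$. To have virtual classes, we assume the following.
\begin{itemize}
\item[(A)] The integers $r$, $L\cdot H^2$ and $\chi(E)-\chi(E(-H))$, which depend only on the type, have no common factor.
\item[(B)] If $r>0$, then $\Ext^3(E,E)_0=0$ for all stable $E$ of this type. If $r=0$, then either $-K_Y$ is ample, or $K_X$ is trivial and $H^1(\cO_X)=0$.
\end{itemize}
Both conditions are automatic for $r=1$. For any $r>0$, condition (B) holds if $K_X\cdot H^2<0$ or $H^0(X,-K_X)\neq0$.

Let $M_n(X,\beta)$ be the moduli space of stable sheaves with $c_2(E)=\beta\in H_2(X,\bZ)$ and $\chi(E)=r\chi(\cO_X)-n$. We will see that it is proper and carries a virtual class and a normalized universal sheaf $\bE$. For $r=1$ and $L=\cO_X$ it is the space $I_n(X,\beta)$ of \cite{MNOP}. With $\pi$ the projection along $X$, the descendants and their partition function are
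\[
\ch_k(\gamma)=\pi_*\big(\ch_k(\bE)\cdot\gamma\big),\qquad
\sZ_X(\tau)=\sum_{H\cdot\beta=d}\ \sum_{n}v^\beta q^n\int_{[M_n(X,\beta)]^\vir}\tau .
\]
On $X'$ we use the type $(r,L',d)$, where $L'$ is the strict transform of $L$, and we set $v^{\cF\beta}=v^\beta$. Let $\Phi:D^b(X')\to D^b(X)$ be the equivalence of Bridgeland and Van den Bergh recalled in Section 3, and put $\delta=c_2(\Phi L')\in Cen(f)$. If $L$ is trivial then $\delta=0$.

Choose a homogeneous basis $\{\gamma_i\}$ of $H^*(X,\bQ)$ and formal variables $t_{k,i}$ of the same parity as $\gamma_i$. Put $\lambda(\bE)=\sum t_{k,i}\ch_k(\gamma_i)$, so that $\sZ_X(e^{\lambda(\bE)})$ is the full descendant potential. Let $\pt$ be the class of a point. For nonzero $(\beta,n)\in Cen(f)\oplus\bZ$, define
\begin{gather*}
\lambda_{\beta,n}(y)=\sum_{j\geqslant0}\frac{y^j}{j!}\sum_i\Big(t_{j+2,i}\int_\beta\gamma_i+n\,t_{j+3,i}\int_{\pt}\gamma_i\Big),\\
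\Theta_{\beta,n}=\sum_{j\geqslant0}\big(n\ch_j(\pt)-\ch_{j+1}(\beta)\big)\,
\frac{\partial^j}{\partial y^j}\bigg|_{y=0}\log\Big(1-(-1)^{rn-L\cdot\beta}\,v^\beta q^n e^{-\lambda_{\beta,n}(y)}\Big),
\end{gather*}
with the logarithm expanded in powers of $v^\beta q^n$. Our main result is as follows.

\begin{theorem}\label{main}
For every flop $f$ and every type satisfying {\rm(A)} and {\rm(B)},
\[
v^\delta\,\sZ_{X'}\big(e^{\lambda(\Phi\bE')}\big)
=\sZ_X\bigg(\exp\Big[\lambda(\bE)+\sum_\beta n_\beta\Big(\sum_{n\geqslant1}\Theta_{-\beta,n}-\sum_{n\geqslant0}\Theta_{\beta,n}\Big)\Big]\bigg).
\]
\end{theorem}

\begin{remark}
By Grothendieck-Riemann-Roch, $\lambda(\Phi\bE')$ is a general linear combination of the descendants of $X'$. The exponent on the right is linear in the descendants of $X$. So the two potentials differ by a change of variables, and each descendant invariant of $X'$ is an explicit finite linear combination of those of $X$.
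\end{remark}

We outline the proof. As in \cite{T1,Ca}, both sides are compared with a moduli space of perverse sheaves. We reach it through spaces of sheaves with torsion along $C$, modeled on those of Nakajima and Yoshioka \cite{NY} for blow-ups of surfaces. Each wall is broken into simple walls by adding flags, following Mochizuki \cite{Mo} (see also \cite{NY,Jo}). On a wall the obstruction theory is neither perfect nor symmetric. However, $K_X$ is trivial near $C$, and we show that this makes the highest obstruction sheaf dual to the infinitesimal automorphisms. This weak symmetry is enough to adapt the symmetrized pull-back of Kuhn, Liu and Thimm \cite{KLT}, and to extend the simple wall-crossing formula of Kiem and Li \cite{KL} to positive virtual dimension. The resulting recursion is solved by conjugating operators on the descendant algebra.

For insertions which do not see the center, the change of variables reduces to a product.

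\begin{corollary}\label{product}
Let $\tau$ be a polynomial in the Pontryagin classes of the virtual tangent bundle and in descendants $\ch_k(\gamma)$ with $\gamma$ supported in $X^\circ$. Let $\cF\tau$ be obtained by replacing each $\gamma$ by $\cF\gamma$. Then
\[
v^\delta\,\sZ_{X'}(\cF\tau)=\sZ_X(\tau)\prod_\beta
\left(\frac{\prod_{n\geqslant1}\big(1-(-1)^{rn+L\cdot\beta}v^{-\beta}q^n\big)^{rn+L\cdot\beta}}
{\prod_{n\geqslant0}\big(1-(-1)^{rn-L\cdot\beta}v^{\beta}q^n\big)^{rn-L\cdot\beta}}\right)^{n_\beta}.
\]
\end{corollary}

For $r=0$ the factor is a product of theta quotients, as Toda \cite{T2} found for Calabi-Yau $3$-folds.

Now let $r=1$ and $L=\cO_X$. Write $\sZ^{cen}_X$ for the series $\sZ_X(1)$ with $d=0$, write $\sZ^0_X$ for its coefficient of $v^0$, and put
\[
\Pi(v)=\prod_\beta\prod_{n\geqslant1}\big(1-(-q)^nv^\beta\big)^{n\,n_\beta}.
\]

\begin{corollary}\label{ke}
Ke's conjecture \cite[Conjecture 1.5]{Ke} holds. More precisely, for every flop and every $\tau$ as in Corollary \ref{product}, we have $\sZ_X^0=\sZ^0_{X'}$ and
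\[
\frac{\sZ_X(\tau)}{\sZ_X^{cen}}=\frac{\sZ_{X'}(\cF\tau)}{\sZ_{X'}^{cen}},\qquad
\sZ^{cen}_X=\sZ_X^0\,\Pi(v),\qquad \sZ^{cen}_{X'}=\sZ_X^0\,\Pi(v^{-1}).
\]
\end{corollary}

Our method also compares the virtual cycles themselves. Let $\mathrm{Chow}_d(Y)$ be the Chow variety of $1$-cycles of degree $d$ on $Y$. Let $\eta$ and $\eta'$ send a subscheme of $X$ or $X'$ to the push-forward of its $1$-cycle.

\begin{theorem}\label{chow}
For every flop and every $d$, the following identity holds with coefficients in the Chow group $A_*(\mathrm{Chow}_d(Y))_\bQ$:
\[
\frac{1}{\Pi(v)}\sum_{H\cdot\beta=d,\ n}v^\beta q^n\,\eta_*[I_n(X,\beta)]^\vir
=\frac1{\Pi(v^{-1})}\sum_{H\cdot\beta=d,\ n}v^\beta q^n\,\eta'_*[I_n(X',\cF\beta)]^\vir .
\]
\end{theorem}

We do not treat the generalized invariants which arise when (A) fails and strictly semistable sheaves occur.

The paper is organized as follows. Section 2 contains the facts on virtual classes that we need, including the formula for a simple wall. In Section 3 we construct the intermediate moduli spaces. Theorem \ref{main} is proved in Section 4, and the other statements above are proved in Section 5.

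\section{Preliminaries on virtual classes}

Chow groups have rational coefficients. For homotopy invariance and torus localization on algebraic spaces, see \cite{Kr}. We write $\bL$ for the cotangent complex truncated to degrees $\geqslant-1$.

By a \emph{space} we mean a separated algebraic space $Q/G$, where $G$ is a reductive group acting freely on a quasi-affine scheme $Q$ of finite type. Passing to cones, one may also allow $Q$ to be quasi-projective with a linearized action. Actions of $\bC^*$ on spaces are assumed to come from $Q$, and when one is present all constructions are equivariant. A \emph{chart} is a smooth morphism from an affine scheme.

On an affine $\bC^*$-scheme, a vector bundle given on an invariant closed subscheme extends to an \'etale neighborhood pulled back from the affine quotient. The same holds for a direct sum decomposition. Indeed, one lifts the relevant idempotent to an invariant matrix and factors its characteristic polynomial. We use this freely.

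\begin{lemma}\label{charts}
Every space $U$ has a chart which is a torsor under a vector bundle. If $\bC^*$ acts with fixed locus $Z$, there is also a chart $U'\to U$ such that $Z'=U'\times_UZ$ is the fixed locus of $U'$ and is a torsor under a vector bundle over $Z$.
\end{lemma}

\begin{proof}
This is a form of Jouanolou's trick. The scheme $Q$ is an invariant open subset of an affine scheme, and its complement is cut out by a finite-dimensional representation of functions. So there is an equivariant affine morphism $Q\to R\setminus0$ for some representation $R$. Pull back the affine variety $\{(w,w^*)\in R\times R^*:\langle w,w^*\rangle=1\}$. The result is affine, and so is its quotient $\tilde U$ by the free action of $G$. This is the first chart.

The fixed locus $Z'$ of $\tilde U$ is a torsor under a vector bundle over $Z$. On a neighborhood of $Z'$, extend the moving part of $\Omega_{\tilde U/U}|_{Z'}$ to a bundle $\Omega^m$. The ideal $I_{Z'}$ surjects onto $\Omega^m|_{Z'}$, so we can lift $\Omega^m\to\Omega^m|_{Z'}$ to $\Omega^m\to I_{Z'}$. Near $Z'$, the zero scheme $U'$ of this map is smooth over $U$, with the same relative dimension as $Z'\to Z$. Hence $U'\times_UZ=Z'$ after shrinking $U'$.
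\end{proof}

Let $M$ be a quasi-affine scheme, closed in a smooth variety $\bA$, and let $\bT\in K^0(M)$. Put
\[
[M,\bT]=\big\{c(T_\bA-\bT)\cap s(M,\bA)\big\}_{\rk\bT}.
\]
This is independent of $\bA$. For a smooth map $\rho:M'\to M$, the exact sequence of normal cones gives
\begin{equation}\label{pull}
[M',\rho^*\bT+T_\rho]=\rho^*[M,\bT];
\end{equation}
see \cite[Examples 4.1.6, 4.2.6]{Fu}. By Lemma \ref{charts} and homotopy invariance, the definition extends uniquely to all spaces so that \eqref{pull} holds. Siebert's formula \cite{Si} states that the virtual class of a perfect obstruction theory with virtual tangent bundle $\bT$ equals $[M,\bT]$. The equivariant version follows by applying it to approximations of the Borel construction.

Call $\bT$ \emph{good} if every chart $\rho:M'\to M$ carries a perfect obstruction theory of class $\rho^*\bT+T_\rho$. For good classes we can compute with ordinary virtual classes on the first chart of Lemma \ref{charts}. It follows that $[M,\bT]$ is then multiplicative under products, and that
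\begin{equation}\label{sympull}
[M',\rho^*\bT+T_\rho-\Omega_\rho]=e(\Omega_\rho)\cap\rho^*[M,\bT]
\end{equation}
for every smooth map $\rho:M'\to M$ of spaces.

Let $\fM$ be an algebraic stack with an obstruction theory $\bT^\vee\to\bL_\fM$, where $\bT$ is perfect of amplitude $[-1,2]$. We call $\fM$ \emph{balanced} if there is an isomorphism of coherent sheaves $h^2(\bT)\cong h^1(\bT^\vee)$. The next lemma is a variant of the symmetrized pull-back of \cite{KLT}.

\begin{lemma}\label{good}
If $\fM$ is balanced and $\rho:M\to\fM$ is a smooth map from a space, then $\bT_M=\rho^*\bT+T_\rho-\Omega_\rho$ is good.
\end{lemma}

\begin{proof}
Work on a chart $M'$, where vector bundles are projective objects. The map $\Omega_{M'/\fM}[-1]\to\bL_\fM$ lifts to $\bT^\vee$. The cone $\bK_1$ of the lift is an obstruction theory for $M'$. Its dual has amplitude $[0,2]$, and $h^2(\bK_1^\vee)=h^2(\bT)$. Since $M$ is a space, we have an exact sequence
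\begin{equation}\label{cot}
\Omega_M\to\Omega_\rho\to h^1(\bT^\vee)\cong h^2(\bT)\to0 .
\end{equation}
Lift the surjection to $\Omega_\rho[-2]\to\bK_1^\vee$, and let $\bK^\vee$ be the cone. It has amplitude $[0,1]$. The triangle $T_\rho[1]\to\bK\to\bK_1$ shows that $\bK\to\bK_1$ is bijective on $h^0$ and surjective on $h^{-1}$. So $\bK\to\bL_{M'}$ is a perfect obstruction theory of the required class.
\end{proof}

In this situation we write $[M]^\vir=[M,\bT_M]$.

For a $K$-theory class $B$ and a series $\varphi=\sum\varphi_jy^j$, put
\[
\tr_{y\in B}\varphi=\sum_jj!\,\ch_j(B)\,\varphi_j .
\]
This is the sum of the values of $\varphi$ at the Chern roots of $B$. If $B$ is a vector bundle, $\rho$ is its bundle of lines, and $y=c_1(\cO(-1))$, then
\begin{equation}\label{proj}
\rho_*\big(\varphi(y)\,e(\Omega_\rho)\big)=(-1)^{\rk B-1}\tr_{y\in B}\varphi .
\end{equation}

We now consider a simple wall. Let $\bC^*$ act on a space $U$, freely outside the fixed locus $Z$, and with a good quotient $U\to N$. Let $\cL$ be the trivial line bundle of weight one, and put $z=c_1(\cL)$. Let $M_>$ and $M_<$ be the GIT quotients of $U$ over $N$ for $\cL^{-1}$ and $\cL$ respectively. For symmetric obstruction theories and $\varphi=1$, the following is the formula of Kiem and Li \cite{KL}. The blow-up in Step 3 is their idea.

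\begin{proposition}\label{simple}
Let $\rho:U\to\fM$ be a smooth invariant map to a balanced stack. Suppose that
\[
\bT_U|_Z=\bT_Z+\cL^{-1}B-\cL B^\vee
\]
with $\bT_Z$ and $B$ of weight zero. Then for every equivariant cohomology class $\varphi$ on $U$,
\[
\varphi\cap[M_>]^\vir-\varphi\cap[M_<]^\vir=(-1)^{\rk B-1}\big(\tr_{z\in B}\varphi|_Z\big)\cap[Z,\bT_Z]
\]
after push-forward to $N$. For $\varphi=1$ this holds in $A_*(N)$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Put $\nu=[U,\bT_U+\cO]\in A^{\bC^*}_*(U)$. By \eqref{pull}, it induces the virtual classes of $M_>$ and $M_<$. By localization, $\nu$ is the push-forward of a unique class $\nu_Z\in A_*(Z)[z^{\pm1}]$.

The master space $(U\times\bP^1)/\!/\bC^*$ of \cite{Tha} is projective over $N$ and smooth over $[U/\bC^*]$. It is the union of $U$ and two fixed divisors $M_>$ and $M_<$, whose normal weights are $1$ and $-1$. Pull $\varphi\cap\nu$ back to the master space and push it forward to $N$. The result is polynomial in $z$, so localization gives
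\[
\varphi\cap[M_>]^\vir-\varphi\cap[M_<]^\vir=-\operatorname{Res}_z(\varphi|_Z\cap\nu_Z).
\]
Let $\equiv$ denote equality modulo classes which are polynomial in $z$. It suffices to prove
\begin{equation}\label{polar}
\nu_Z\equiv(-1)^{\rk B}\tr_{y\in B}\frac1{z-y}\cap[Z,\bT_Z].
\end{equation}
By \eqref{pull} and homotopy invariance, we may check this on the chart $(U',Z')$ of Lemma \ref{charts}. We may also replace $U'$ by \'etale neighborhoods of $Z'$. Let $\nu'$ be the pull-back of $\nu$.

\emph{Step 2.} Embed $U'$ in a representation $\bA$, with ideal $I$. Let $\bK$ be the obstruction theory of Lemma \ref{good}. Lift $\Omega_\bA|_{U'}\to\bL_{U'}$ to $\bK$. The cone of the lift is $\cE^\vee[1]$ for a vector bundle $\cE$, and we obtain a surjection $\cE^\vee\to I/I^2$.

The vector field of the action gives a map $\cO[1]\to T_\rho[1]\to\bK\to\cE^\vee[1]$. This is an invariant section $\sigma$ of $\cE^\vee$, and its image in $I/I^2$ is zero. By \eqref{cot}, the image of $h^1(\bK^\vee)\to\Omega_\rho$ equals the image of $\Omega_U$. The vector field maps $\Omega_U$ onto the ideal of $Z$. Hence the image of $\sigma:\cE\to\cO_{U'}$ is the ideal of $Z'$.

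Replace $\bA$ by an \'etale neighborhood of $Z'$. We may then assume that $\cE=\cE^f\oplus\cE^m$ is defined on $\bA$, where the summands restrict to the fixed and moving parts on $\bA^{\bC^*}$. The surjection above lifts to an invariant section $s=(s^f,s^m)$ with zero scheme $U'$. Extend $\sigma=(\sigma^f,\sigma^m)$ invariantly to $\bA$. Then $\sigma(s)\in I^2$, so $\sigma(s)=a(s,s)$ for an invariant bilinear form $a$. Replacing $\sigma$ by $\sigma-a(s,\cdot)$, we arrange that $\sigma(s)=0$.

Let $W\subset\bA$ be the zero scheme of $s^f$, and let $[W]^\vir=e(\cE^f,s^f)\cap[\bA]$ be the localized Euler class. Then $W\cap\bA^{\bC^*}=Z'$, and $\sigma^m(s^m)=0$ on $W$. The ideal $J$ of $Z'$ in $W$ is generated by $s^m$, $\sigma^m$ and $\sigma^f$. Since $J/J^2$ has no weight zero part, Nakayama's lemma lets us shrink $\bA$ so that $s^m$ and $\sigma^m$ generate $J$.

Thus $\sigma^m$ is surjective near $U'\setminus Z'$. There $s$ is a section of the bundle $\ker\sigma$, which is an extension of $\cE^f$ by $\ker\sigma^m$. By Siebert's formula,
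\begin{equation}\label{reduced}
\nu'=e(\ker\sigma,s)\cap[\bA]=e(\ker\sigma^m,s^m)\cap[W]^\vir\qquad\text{on }U'\setminus Z'.
\end{equation}

\emph{Step 3.} Let $\iota:\bA^{\bC^*}\to\bA$ be the inclusion, with normal bundle $\cN$. Then $\iota^![W]^\vir$ is the pull-back of $[Z,\bT_Z]$. On $Z'$ we have $\cN-\cE^m=\cL^{-1}B-\cL B^\vee$. Write $e_h$ for the Euler class after adding $h$ to each Chern root, and put $g(h)=e_h(\cE^m)/e_h(\cN)$. In terms of the Chern roots $y_i$ of $B$, we have $g(h)=\prod_i(h+z-y_i)/(h-z+y_i)$. Therefore
\begin{equation}\label{g}
g(0)=(-1)^{\rk B},\qquad \tfrac12g'(0)=(-1)^{\rk B}\tr_{y\in B}\frac1{z-y}.
\end{equation}

The class $[W]^\vir$ is a $\bQ[z]$-linear combination of classes of invariant subvarieties $\Sigma\subset W$ \cite{Bri}. For each such $\Sigma$ we construct $\nu_\Sigma\in A_*^{\bC^*}(U')$ which restricts to $e(\ker\sigma^m,s^m)\cap[\Sigma]$ on $U'\setminus Z'$, and which satisfies
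\begin{equation}\label{sigma}
\nu_\Sigma\equiv\tfrac12g'(0)\cap\iota^![\Sigma]
\end{equation}
after localization. By \eqref{reduced}, the corresponding combination of the $\nu_\Sigma$ differs from $\nu'$ by an element of $A_*(Z')[z]$. So \eqref{g} and \eqref{sigma} imply \eqref{polar}.

If $\Sigma\subset Z'$, put $\nu_\Sigma=0$. Then \eqref{sigma} holds because $\iota^![\Sigma]=e(\cN)\cap[\Sigma]$, and $g'(0)e(\cN)$ is the derivative at $h=0$ of the polynomial $e_h(\cE^m)-g(0)e_h(\cN)$.

Otherwise, let $\tilde\Sigma$ be the blow-up of $\Sigma$ along $J$. Let $D\subset\bP(\cN|_{Z'})$ be the exceptional divisor, and put $h=c_1(\cO(-D))$. Then $s^m$ and $\sigma^m$ induce maps
\[
\cO\xrightarrow{\ \tilde s\ }\cE^m(-D)\xrightarrow{\ \tilde\sigma\ }\cO(-2D).
\]
They have no common zero, and their composite vanishes because $\tilde\Sigma$ is integral. So $\tilde\nu=e(\ker\tilde\sigma,\tilde s)\cap[\tilde\Sigma]$ is defined on the zero scheme of $\tilde s$. Let $\nu_\Sigma$ be its push-forward to $U'$.

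On $\tilde\Sigma$ we have $2h\cap\tilde\nu=e_h(\cE^m)\cap[\tilde\Sigma]$ and $h\cap[\tilde\Sigma]=-[D]$. All fixed points of $\tilde\Sigma$ lie in $D$, and $h$ has nonzero weight at them, so $h$ is invertible after localization. Let $\varpi:\bP(\cN|_{Z'})\to Z'$ be the projection. Since $U'$ and $W$ have the same fixed locus, we obtain
\[
\nu_\Sigma=-\tfrac12\,\varpi_*\big(h^{-2}e_h(\cE^m)\cap[D]\big).
\]
Write $[D]=\sum_{0\leqslant i<\rk\cN}h^i\cap\varpi^*b_i$. The excess intersection formula gives $\iota^![\Sigma]=\varpi_*(e(\cN/\cO(-1))\cap[D])=b_0$.

Let $u(h)$ be a Laurent polynomial. Then $\varpi_*u(h)$ is the coefficient of $h^{-1}$ in the expansion of $u(h)/e_h(\cN)$ at $h=\infty$, minus the same coefficient in the expansion at $h=0$. Indeed, this is true for polynomials, and both sides vanish on multiples of $e_h(\cN)$. For $u(h)=h^{i-2}e_h(\cE^m)$, the term at $\infty$ is polynomial in $z$. Hence
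\[
\nu_\Sigma\equiv\tfrac12\big(g'(0)\cap b_0+g(0)\,b_1\big)\equiv\tfrac12g'(0)\cap b_0,
\]
which is \eqref{sigma}.
\end{proof}

\section{Sheaves with torsion along the center}

Recall that $Y$ has isolated compound Du Val singularities, that $Rp_*\cO_X=\cO_Y$, and that $K_X=p^*K_Y$ is trivial on a Zariski neighborhood of $C$.

We begin with two consequences of (A). The numbers $\chi(E\otimes\xi)$, for $\xi$ equal to $[\cO_x]$, $(1-H^{-1})^2$ and $1-H^{-1}$, have no common factor, since the second is congruent to $L\cdot H^2$ modulo $r$. These three classes are represented by complexes supported in $X^\circ$. So we can fix a complex $\xi$ supported in $X^\circ$ with $\chi(E\otimes\xi)=1$. For $r=1$ we take $\xi=\cO_x$. In all moduli problems for sheaves of our type, we \emph{normalize} $E$ by a trivialization of the line $\det R\Gamma(E\otimes\xi)$. This removes the scalar automorphisms and fixes the universal sheaf $\bE$.

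Secondly, if $0<a<1$, then no subsheaf of $p_*E$ has Hilbert polynomial equal to $a$ times that of $p_*E$ up to a constant. Otherwise $a$ times each of the three numbers would be an integer. Hence semistability of $p_*E$ implies stability. Moreover, if $p_*E$ is pure, its stability depends only on $E|_{X^\circ}$.

Fix a very ample line bundle $A$ on $X$. A sheaf $F$ is \emph{contracted} if it is supported on $C$. Its slope is $\chi(F)/(A\cdot[F])\in\bQ\cup\{+\infty\}$. Let $\cB_\mu$ be the abelian category of contracted semistable sheaves of slope $\mu$. Since $R^1p_*\cO_X=0$, a nonzero section of a contracted sheaf generates a subsheaf with $\chi>0$. Thus $p_*F=0$ if and only if all nonzero subsheaves of $F$ have slope $\leqslant0$.

Call a sheaf $E$ of our type \emph{admissible} if $p_*E$ is stable. Let $E_C$ be the maximal contracted subsheaf of $E$. Then $E$ is admissible if and only if $p_*E_C=0$ and $E/E_C$ is stable.

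The \emph{class} of a sheaf is $(-c_2,\chi)\in H_2(X,\bZ)\oplus\bZ$. We write $\kappa$ for classes of admissible sheaves, and $\alpha=(\beta,n)$ for classes $([F],\chi(F))$ of contracted sheaves. Put
\[
x^\kappa=v^{c_2}q^{r\chi(\cO_X)-\chi},\qquad x^\alpha=v^{-\beta}q^{-n},
\]
so that $x^{\kappa+\alpha}=x^\kappa x^\alpha$. For an integer $c$, let $\Gamma_c$ be the set of $\kappa$ with $\chi\geqslant c$ and $A\cdot c_2\geqslant c$. It is preserved by subtracting the class of a contracted sheaf of slope $\leqslant0$.

\begin{lemma}\label{bounded}
The stable sheaves with $\chi\geqslant c$ form a bounded family. So do the admissible sheaves with class in $\Gamma_c$.
\end{lemma}

\begin{proof}
We use the following case of \cite[Theorem 4.4]{La}. Consider pure sheaves on $Y$ whose maximal slope is bounded above, and whose Hilbert polynomial is fixed up to its constant term. Those with $\chi$ bounded below form a bounded family. In particular $\chi$ is bounded above.

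Let $E$ be stable and fix $j\in\bZ$. Choose $k$ such that $kH-jA$ is generated on $X^\circ$ by global sections. A general section embeds $p_*(E(jA))$ in the stable sheaf $(p_*E)(kH)$. So the result above applies to $p_*(E(jA))$, and
\[
\chi(E(jA))\leqslant\chi\big(p_*(E(jA))\big)
\]
is bounded above. Up to a constant depending on $j$, the left side equals $\chi(E)-jA\cdot c_2(E)$. Taking $j=0,\pm1$ and using $\chi(E)\geqslant c$, we find that $E$ has only finitely many possible Hilbert polynomials with respect to $A$.

It follows that, for each $j$, the sheaves $p_*(E(jA))$ form a bounded family and $R^1p_*(E(jA))$ has bounded length. So each $h^i(E(jA))$ is bounded. The Koszul complex and Kleiman's criterion \cite[Theorem 1.7.8]{HuL} now give the first claim.

Let $E$ be admissible with class in $\Gamma_c$. Then $\chi(E/E_C)\geqslant c$, so $E/E_C$ lies in a bounded family. Hence $E_C$ has bounded degree and Euler characteristic. Its subsheaves have slope $\leqslant0$, so it lies in a bounded family too.
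\end{proof}

Let $\msub(E)$ be the largest slope of a nonzero contracted subsheaf of $E$, or $-\infty$ if there is none. Let $\mquo(E)$ be the smallest slope of a nonzero contracted quotient, or $+\infty$ if there is none. A stable contracted sheaf is simple, so it is scheme-theoretically supported on a fiber of $p$. Thus $\mquo(E)$ is the minimal Harder-Narasimhan slope of the restriction of $E$ to the exceptional fibers. By generic flatness and the existence of relative Harder-Narasimhan filtrations, admissibility and these two functions are constructible in families. In particular, the two functions take finitely many values on the admissible sheaves with class in $\Gamma_c$. We call these values \emph{walls}.

For rational $\mu\leqslant0$, define stacks of normalized admissible sheaves by
\[
\fM_\mu:\ \msub\leqslant\mu\leqslant\mquo,\qquad
M^-_\mu:\ \msub<\mu\leqslant\mquo,\qquad
M^+_\mu:\ \msub\leqslant\mu<\mquo .
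\]
We fix $c$ and consider only classes in $\Gamma_c$. If $\mu$ lies below all walls, then all three stacks parametrize the stable sheaves. If there is no wall strictly between $\mu_1<\mu_2$, then $M^+_{\mu_1}=M^-_{\mu_2}$.

For admissible $E$, the direct image of $E|_{X^\circ}$ on $Y$ is a coherent stable sheaf. So $E|_{X^\circ}$ is simple, and every automorphism of the normalized sheaf has the form $1+\phi$ with $\phi|_{X^\circ}=0$. If $E\in\fM_\mu$, then $\phi(E)$ is both a contracted subsheaf and a quotient of $E$, so it lies in $\cB_\mu$. In particular $M_\mu^\pm$ have trivial stabilizers.

\begin{lemma}\label{gms}
The stack $\fM_\mu(\kappa)$ is of finite type and has a separated good moduli space.
\end{lemma}

\begin{proof}
For a sheaf $S$, let $P(S)$ be the polynomial $\chi(S(mH))-\mu A\cdot\ch_2(S)$ in $m$, and let $a(S)$ be its coefficient of $m^{\dim E}$. Put
\[
\vartheta(S)=P(S)-\frac{a(S)}{a(E)}P(E)\in\bQ[m],
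\]
and order $\bQ[m]$ lexicographically. For contracted $S$ we have $\vartheta(S)=\chi(S)-\mu A\cdot[S]$. Using (A), we see that $E\in\fM_\mu$ if and only if $\vartheta(S)\leqslant0$ for all subsheaves $S\subset E$.

This condition is constructible. It is stable under generization because Quot schemes are proper. So it is open, and it is quasi-compact by Lemma \ref{bounded}. The same holds if the determinant varies in its algebraic equivalence class. By \cite[\S7]{AHH}, a substack of the stack of coherent sheaves defined in this way by an additive, locally constant function has a separated good moduli space whenever it is open and quasi-compact. Fixing the determinant and normalizing are affine morphisms, so they preserve this property.
\end{proof}

We next add flags. From now on, for given $\mu$, the letter $\alpha$ ranges over the classes $(\beta,n)$ with $\beta$ represented by an effective cycle on $C$ and $n=\mu A\cdot\beta$. Call $\alpha$ \emph{relevant} if $\kappa+\alpha\in\Gamma_c$ for some $\kappa$ with $\fM_\mu(\kappa)\neq\emptyset$. There are finitely many relevant classes. Choose $m>-\mu$ such that the sheaves of $\fM_\mu$ with class in $\Gamma_c$, and the sheaves of $\cB_\mu$ with relevant class, are $m$-regular with respect to $A$. On these sheaves $V(E)=H^0(E(mA))$ is an exact functor. Its dimension is given by the additive function $\ell=\chi(E(mA))$ of the class, and $\ell(\alpha)>0$ for $\alpha\neq0$.

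Choosing bases of $V(E)$ gives $\fM_\mu(\kappa)=[Q/GL_{\ell(\kappa)}]$. Here $Q$ is quasi-projective, and it is affine over the good moduli space. Consider the bundle over $\fM_\mu(\kappa)$ of flags
\[
V_1\subset\dots\subset V_k\subset V(E),\qquad\dim V_i=i,
\]
with the relatively ample class $\det V\otimes\bigotimes_i(\det V_i)^{-\theta_i}$, where $\theta_i\in\bQ_{>0}$. Its GIT quotient is projective over the good moduli space of $\fM_\mu(\kappa)$.

A one-parameter subgroup with a limit in $Q$ is a filtration of $E$ whose associated graded sheaf lies in $\fM_\mu$. All graded pieces but one lie in $\cB_\mu$, and the remaining piece has weight zero by the normalization. Conversely, a subsheaf or quotient in $\cB_\mu$ gives such a filtration, since $\vartheta$ vanishes on it. For a subsheaf or quotient $F\in\cB_\mu$, let $V_i(F)\subset V(F)$ be the intersection with $V_i$ or the image of $V_i$, and put
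\[
\theta(F)=\sum_i\theta_i\dim V_i(F)-\dim V(F).
\]
The Hilbert-Mumford criterion for schemes projective over an affine base \cite{GHH} says that $(E,V_\bullet)$ is semistable if and only if
\begin{equation}\label{HM}
\theta(F)\leqslant0\ \text{ for subsheaves }F\in\cB_\mu,\qquad
\theta(F)\geqslant0\ \text{ for quotients }F\in\cB_\mu .
\end{equation}
For $k=0$ the semistable locus is $M^+_\mu(\kappa)$.

\begin{lemma}\label{proper}
The spaces $M^\pm_\mu(\kappa)$ and the good moduli space of $\fM_\mu(\kappa)$ are proper.
\end{lemma}

\begin{proof}
First let $\mu$ lie below all walls. Let $R$ be a discrete valuation ring, and let $E$ be a stable sheaf over its fraction field. By Langton's theorem \cite[Theorem 2.B.1]{HuL}, $p_*E$ extends to a flat family of stable sheaves on $Y_R$. This gives a sheaf on $X_R\setminus(C\times0)$. The curve $C\times0$ has codimension at least two in each component of the support, so the direct image of this sheaf on $X_R$ is coherent. It is flat over $R$, and its special fiber has no contracted subsheaf. So the special fiber is stable. Together with Lemma \ref{gms}, this proves properness.

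Now use induction on the walls. Suppose that $M^-_\mu(\kappa)$ is proper for all $\kappa\in\Gamma_c$. Any $E\in\fM_\mu(\kappa)$ has a maximal subsheaf $F\in\cB_\mu$. We have $E/F\in M^-_\mu$, and $E$ specializes to $E/F\oplus F$. So the good moduli space is covered by the images of finitely many products of $M^-_\mu(\kappa-\alpha)$ with the projective moduli scheme of semistable sheaves of class $\alpha$. Being separated, it is proper. Then so is the GIT quotient $M^+_\mu(\kappa)$.
\end{proof}

The stack $\fM_\mu$ has the usual obstruction theory $\bT^\vee\to\bL_{\fM_\mu}$ \cite{Th,STV}. For $r>0$, the complex $\bT$ is the trace-free part of $\RHom(\bE,\bE)[1]$. For $r=0$, one takes the cone of the identity $\cO[1]\to\RHom(\bE,\bE)[1]$ and, if $K_X$ is trivial, the fiber of the trace map from this cone to $\cO[-2]$. In all cases the class of $\bT$ is $\chi(\cO_X)-\RHom(\bE,\bE)$.

\begin{lemma}\label{balanced}
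The stack $\fM_\mu$ is balanced.
\end{lemma}

\begin{proof}
If $K_X$ is trivial, this is Serre duality. Otherwise, let $S\to\fM_\mu$ be a map from an affine scheme of finite type, and let $\cG$ be a coherent sheaf on $S$. By Serre duality, $\Hom(h^2(\bT),\cG)$ is the group of maps $\bE\to\bE\otimes K_X\otimes\cG$, required to be trace-free if $r>0$. Similarly, $\Hom(h^1(\bT^\vee),\cG)$ is the group of maps $\bE\to\bE\otimes\cG$ modulo scalars. Since $\chi(E\otimes\xi)=1$, we identify the latter with the group of maps which have trace zero on $R\pi_*(\bE\otimes\xi)$.

We claim that each of the two groups consists exactly of the maps which vanish on $S\times X^\circ$. A trivialization of $K_X$ near $C$ then identifies the two groups, naturally in $S$ and $\cG$, and the lemma follows.

Both trace conditions make sense for maps defined only over $S\times X^\circ$. It suffices to show that such maps, when they satisfy the trace condition, are zero. These maps form left exact functors of $\cG$. By induction on length and Krull's intersection theorem, we may assume that $\cG$ is the residue field at a point $E$.

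The second case holds because $E|_{X^\circ}$ is simple. In the first case, suppose that $r>0$. The direct image of $E|_{X^\circ}$ on $X$ is then a stable sheaf of our type, and (B) applies to it. If $r=0$, let $G$ be the direct image of $E|_{X^\circ}$ on $Y$. The image $G_1$ of a nonzero map $G\to G\otimes K_Y$ would be a quotient of $G$ with $G_1\otimes K_Y^{-1}\subset G$. Since $-K_Y$ is ample, this contradicts the slope semistability of $G$.
\end{proof}

In particular $h^2(\bT)=0$ on $M_\mu^\pm$, so these spaces carry the usual virtual classes. The proof also shows that (B) is a condition on $X^\circ$. So (A) and (B) hold for $X'$, and everything above applies to $X'$.

We now compare the two sides at $\mu=0$. The contracted sheaves with $\msub\leqslant0$ form the torsion-free class of a torsion pair on $\mathrm{Coh}(X)$, and so do those with $\msub<0$. The corresponding tilts are the categories ${}^{-1}\mathrm{Per}(X/Y)$ and ${}^{0}\mathrm{Per}(X/Y)$ respectively \cite[\S3.1]{VdB}. By \cite{Br,VdB}, there is a Fourier-Mukai equivalence $\Phi:D^b(X')\to D^b(X)$ over $Y$ which is the identity on $X^\circ$, satisfies $Rp_*\Phi=Rp'_*$, and takes ${}^{-1}\mathrm{Per}(X'/Y)$ onto ${}^0\mathrm{Per}(X/Y)$.

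\begin{lemma}\label{perverse}
The functor $\Phi$ induces an isomorphism $M^+_0(X')\cong M^-_0(X)$ which preserves virtual classes. It preserves $\chi$, and $c_2(\Phi E')=\cF^{-1}c_2(E')+\delta$. A contracted sheaf of class $(\beta',n)$ is sent to a complex of class $(\cF^{-1}\beta',n)$.
\end{lemma}

\begin{proof}
Let $E$ be an object of either tilt which has no nonzero subobject supported on the center. Then $\mathcal H^{-1}(E)=0$, so $E$ is a sheaf in the torsion class. For a sheaf in the torsion class, having no such subobject means that $E_C$ lies in the torsion-free class. So these objects are the sheaves with $\msub\leqslant0<\mquo$ in the case of ${}^{-1}\mathrm{Per}$, and those with $\msub<0\leqslant\mquo$ in the case of ${}^0\mathrm{Per}$. The functor $\Phi$ matches the two collections, and therefore also their flat families. It preserves admissibility, the condition on the determinant, the normalization and $\RHom(\bE,\bE)$. By Siebert's formula it preserves the virtual classes.

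A topological $K$-theory class on $X'$ with rank zero and $c_1=0$ restricts to zero on the center. So it comes from a compactly supported class on $X^\circ$, where $\Phi$ is the identity. Apply this to contracted sheaves and to $[E']-(r-1)[\cO]-[L']$ to obtain the remaining statements.
\end{proof}

Finally we need a local count. Let $P_\alpha$ be the moduli space of pairs $(F,u)$, where $F\in\cB_\mu$ has class $\alpha$, and $u\in V(F)$ does not lie in $V(F_1)$ for any proper subsheaf $F_1\in\cB_\mu$. These are the stable pairs of Joyce and Song, and $P_\alpha$ is a projective scheme \cite[\S12.1]{JS}. It is smooth over the stack of sheaves in $\cB_\mu$, which is balanced by Serre duality. So Lemma \ref{good} gives a class $[P_\alpha]^\vir$ of dimension zero, with
\[
\bT_{P_\alpha}=-\RHom(\bF,\bF)+V(\bF)-V(\bF)^\vee .
\]

\begin{lemma}\label{pairs}
For relevant $\alpha$, the number $(-1)^{\ell(\alpha)}\deg[P_\alpha]^\vir$ is the coefficient of $x^\alpha$ in
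\[
\prod_{(\beta,n):\ n=\mu A\cdot\beta}\big(1-x^{(\beta,n)}\big)^{\ell(\beta,n)\,n_\beta}.
\]
\end{lemma}

\begin{proof}
We use the deformation which defines $n_\beta$, as Toda does in \cite{T2}. It is obtained by perturbing, at each singular point of $Y$, the classifying arc in the base of a simultaneous partial resolution; see \cite[\S2]{BKL} and \cite[\S2]{NW}. By finite determinacy the arc may be taken algebraic. This gives a smooth family $\mathcal X$ of quasi-projective $3$-folds with trivial canonical bundle over a pointed curve $(\Delta,0)$, with a fiberwise small projective contraction. The completion of $\mathcal X_0$ along its exceptional curve is the completion of $X$ along $C$. For general $t$, the exceptional curve of $\mathcal X_t$ is a disjoint union of $(-1,-1)$-curves, of which $n_\beta$ specialize to the class $\beta$. After passing to \'etale neighborhoods, $A$ extends to $\mathcal X$ and the exceptional locus is proper over $\Delta$.

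The pairs supported on the exceptional locus form a scheme projective over $\Delta$. The proof of Lemma \ref{good}, applied over $\Delta$, gives relative perfect obstruction theories on its charts. So the virtual classes of the fibers are the Gysin restrictions of a single class, and we may compute the degree on $\mathcal X_t$.

A semistable sheaf supported on a $(-1,-1)$-curve is a direct sum of $j$ copies of one line bundle on the curve. If this line bundle has $\dim V=\ell$, then the corresponding pairs form the Grassmannian $\mathrm{Gr}(j,\ell)$, and $\bT=T-\Omega$ on it. Its virtual degree is $(-1)^{j(\ell-j)}\binom\ell j$. Multiplying by $(-1)^{j\ell}x^j$ and summing over $j$ gives $(1-x)^\ell$. Disjoint curves contribute independent factors.
\end{proof}

\section{Proof of the main result}

Let $\bD$ be the free supercommutative algebra on the symbols $\ch_k(\gamma_i)$ of nonnegative cohomological degree. By Grothendieck-Riemann-Roch, we regard the components of $\ch(V)$ as linear elements of $\bD$. For $\alpha=(\beta,n)$, let $\cR_\alpha$ stand for $\RHom(F,\bE)$, where $F$ has class $\alpha$. Thus
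\[
\ch_j(\cR_\alpha)=\ch_{j+1}(\beta)-n\ch_j(\pt),
\]
and on our moduli spaces $\cR_\alpha$ has rank $\chi_\alpha=L\cdot\beta-rn$.

Let $S_\alpha(y):\bD\to\bD[y]$ be the algebra homomorphism which replaces $\ch(\bE)$ by $\ch(\bE)+e^y(\beta+n\pt)$. These operators commute, and they satisfy
\[
S_{\alpha+\alpha'}(y)=S_\alpha(y)S_{\alpha'}(y),\qquad
S_\alpha(y)\lambda=\lambda+\lambda_{\beta,n}(y),\qquad
S_\alpha(y)\ch(V)=\ch(V)+\ell(\alpha)e^y .
\]
Call $\tau\in\bD$ \emph{neutral} if it is fixed by $S_\alpha(y)$ for all $\alpha\in Cen(f)\oplus\bZ$. The elements $\ch_j(\cR_\alpha)$ are neutral, since the classes $\beta$ and $\pt$ have zero products with one another.

Let $\sZ^\pm_\mu(\tau)=\sum_\kappa x^\kappa\int_{[M^\pm_\mu(\kappa)]^\vir}\tau$. The change across one wall is as follows.

\begin{proposition}\label{wall}
For $\mu\leqslant0$ and $\tau\in\bD$ we have $\sZ^+_\mu(\tau)=\sZ_\mu^-(e^{\mathsf W}\tau)$, where
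\[
\mathsf W=\sum_{\alpha=(\beta,n):\ n=\mu A\cdot\beta}n_\beta\,\tr_{y\in\cR_\alpha}\log\big(1-(-1)^{\chi_\alpha}x^\alpha S_\alpha(y)\big).
\]
\end{proposition}

\begin{proof}
Fix $c$ and $m$ as in Section 3. Throughout, we discard the monomials $x^\kappa$ with $\kappa\notin\Gamma_c$.

Let $M_k(\kappa)$ be the semistable locus for flags of length $k$ with all $\theta_i=\ell(\kappa)+1$. By \eqref{HM}, it is defined by two conditions: $V_k(F)=0$ for every subsheaf $F\in\cB_\mu$, and $V_k(F)\neq0$ for every nonzero quotient $F\in\cB_\mu$. So $M_0(\kappa)=M_\mu^+(\kappa)$. For $k=\ell(\kappa)$, the space $M_k(\kappa)$ is the full flag bundle of $V$ over $M^-_\mu(\kappa)$. For $k>\ell(\kappa)$ it is empty. Put $y_i=c_1(V_i/V_{i-1})$ and $\bD_k=\bD[y_1,\dots,y_k]$. We set $\ch(V_k)=\sum_{i\leqslant k}e^{y_i}$, and we let the operators $S_\alpha$ fix the $y_i$.

\emph{Step 1: simple walls.} On flags of length $k+1$, keep $\theta_1,\dots,\theta_k$ as above, and let $\theta_{k+1}=s$ vary in $(0,\ell(\kappa)+1]$. For $s<1$ the semistable locus is the bundle of lines $\bP(V/V_k)$ over $M_k(\kappa)$. For $s=\ell(\kappa)+1$ it is $M_{k+1}(\kappa)$. It changes only at integer values of $s$.

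Let $(E,V_\bullet)$ be semistable, and put $\cL=V_{k+1}/V_k$. Consider the algebra of endomorphisms $\phi$ of $(E,V_\bullet)$ which vanish on $X^\circ$. It acts faithfully on $\cL$. Indeed, suppose that $\phi$ acts by zero, and let $F=\phi(E)\in\cB_\mu$. Then $\phi(V_{k+1})\subset V_k\cap V(F)=0$. So the quotient $F$ has $\theta(F)=-\dim V(F)$, and $F=0$ by \eqref{HM}.

Hence this algebra is zero, or it is spanned by an idempotent. In the second case
\[
E=E_0\oplus F,\qquad V_k\subset V(E_0),\qquad V_{k+1}=V_k\oplus\bC u,\quad u\in V(F),
\]
where $F\in\cB_\mu$ has a class $\alpha$ with $\ell(\alpha)=s$.

Such a direct sum is semistable if and only if $(E_0,V_\bullet)\in M_k(\kappa-\alpha)$ and $(F,u)\in P_\alpha$. These conditions are necessary by \eqref{HM}. Conversely, assume that they hold. A subsheaf $F_1\in\cB_\mu$ has $V_k(F_1)=V_k(F_1\cap E_0)=0$. If $V_{k+1}(F_1)\neq0$, then the image of $F_1$ in $F$ contains $u$ and so equals $F$. In either case $\theta(F_1)\leqslant0$. If a quotient $F_2\in\cB_\mu$ has $V_k(F_2)\neq0$, then $\theta(F_2)>0$. Otherwise $E_0$ maps to zero in $F_2$. Then $F_2$ is a quotient of $F$, in which $u$ is nonzero unless $F_2=0$, and so $\theta(F_2)\geqslant0$.

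For an integer $s$, let $U$ be the $\bC^*$-torsor of $\cL$ over the semistable stack. We have shown that $U$ is a space, and that $\bC^*$ acts freely outside the fixed locus $Z$. Decomposing the universal family over $Z$ into weight spaces gives
\[
Z=\coprod_{\ell(\alpha)=s}M_k(\kappa-\alpha)\times P_\alpha,\qquad \bE|_Z=\bE_0\oplus\cL\otimes\bF .
\]
The good quotient of $U$ is proper by Lemma \ref{proper}. Increasing $s$ twists the linearization by a positive power of $(\cL\otimes\det V_k)^{-1}$, and the stabilizers act trivially on $\det V_k$. So $M_>$ and $M_<$ are the semistable loci just above and just below $s$.

\emph{Step 2: a recursion.} The relative tangent bundle of $\rho:U\to\fM_\mu$ has class
\[
T_\rho=\cO+\sum_{i\leqslant k+1}(V_i/V_{i-1})^\vee\otimes(V-V_i).
\]
On $Z$, its moving part is $\cL^{-1}(V(\bE_0)-V_k)+\cL\,V(\bF)\otimes V_k^\vee$. Since $K_X$ is trivial near $C$, we have $\RHom(\bE_0,\bF)=-\RHom(\bF,\bE_0)^\vee$ in $K$-theory. It follows that
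\begin{gather*}
\bT_U|_Z=\bT_{M_k(\kappa-\alpha)}+\bT_{P_\alpha}+\cL^{-1}B-\cL B^\vee,\\
B=V(\bE_0)-V_k-V(\bF)^\vee\otimes V_k-\RHom(\bF,\bE_0).
\end{gather*}
By Lemma \ref{balanced}, Proposition \ref{simple} applies. Since $[P_\alpha]^\vir$ is a zero-cycle, we may restrict all classes to a point of $P_\alpha$. Then $B$ becomes
\[
B_\alpha=V-V_k-\big(\cR_\alpha+\ell(\alpha)V_k\big),
\]
and an insertion $\varphi\in\bD_{k+1}$ becomes $S_\alpha(y)\varphi$, where $y=y_{k+1}=z$. Summing over all walls $s$, we get
\begin{equation}\label{rec}
\int_{[M_{k+1}(\kappa)]^\vir}\varphi=\sum_\alpha(-1)^{\rk B_\alpha-1}\deg[P_\alpha]^\vir
\int_{[M_k(\kappa-\alpha)]^\vir}\tr_{y\in B_\alpha}S_\alpha(y)\varphi .
\end{equation}
The term $\alpha=0$ is the integral over $\bP(V/V_k)$, computed by \eqref{sympull} and \eqref{proj}.

To absorb the signs, put
\[
G_k(\varphi)=\sum_\kappa(-1)^{\sum_{i=1}^k(\ell(\kappa)-i)}\,x^\kappa\int_{[M_k(\kappa)]^\vir}\varphi,\qquad
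p_\alpha=(-1)^{\ell(\alpha)+\chi_\alpha}\deg[P_\alpha]^\vir .
\]
Since $\rk B_\alpha=\ell(\kappa)-\ell(\alpha)-k-k\ell(\alpha)-\chi_\alpha$, equation \eqref{rec} reads
\[
G_{k+1}=G_k\circ\mathsf R_k,\qquad \mathsf R_k=\sum_\alpha p_\alpha x^\alpha\tr_{y\in B_\alpha}S_\alpha(y).
\]
By Lemma \ref{pairs},
\begin{equation}\label{exp}
\sum_\alpha p_\alpha x^\alpha=\exp\Big(\sum_\alpha\ell(\alpha)\epsilon_\alpha x^\alpha\Big),\qquad
\epsilon_\alpha=-(-1)^{\chi_\alpha}\sum_{\alpha=j\cdot(\beta,n),\ j\geqslant1}\frac{n_\beta}{j^2}.
\end{equation}

\emph{Step 3: solving the recursion.} Define
\[
\mathsf A_k=\sum_\alpha\epsilon_\alpha x^\alpha\tr_{w\in\cR_\alpha+\ell(\alpha)V_k}S_\alpha(w),\qquad
\mathsf I_k=\tr_{y\in V-V_k}:\bD_{k+1}\to\bD_k .
\]
Then $\mathsf A_0=\mathsf W$. The terms of $\mathsf A_k$ commute with one another, because the shifts fix $\ch(\cR_\alpha)$ and $\ch(V_k)$. We have $\mathsf A_{k+1}=\mathsf A_k+\sum\ell(\alpha)\epsilon_\alpha x^\alpha S_\alpha(y)$, so \eqref{exp} gives
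\[
e^{\mathsf A_{k+1}}=e^{\mathsf A_k}\,\mathsf P,\qquad \mathsf P=\sum_\alpha p_\alpha x^\alpha S_\alpha(y).
\]
From $S_\alpha(w)\ch(V)=\ch(V)+\ell(\alpha)e^w$ we get
\[
\mathsf A_k\mathsf I_k-\mathsf I_k\mathsf A_k=\mathsf C,\qquad
\mathsf C=\sum_\alpha\ell(\alpha)\epsilon_\alpha x^\alpha\tr_{y\in\cR_\alpha+\ell(\alpha)V_k}S_\alpha(y).
\]
The operator $\mathsf C$ commutes with $\mathsf A_k$. Hence $e^{-\mathsf A_k}\mathsf I_ke^{\mathsf A_k}=\mathsf I_k-\mathsf C$.

The class $\cR_\alpha+\ell(\alpha)V_k$ is additive in $\alpha$, so multiplying $x^\alpha$ by it is a derivation. Applying this derivation to \eqref{exp} gives
\[
\mathsf C\,\mathsf P=\sum_\alpha p_\alpha x^\alpha\tr_{y\in\cR_\alpha+\ell(\alpha)V_k}S_\alpha(y).
\]
Therefore $\mathsf R_k=(\mathsf I_k-\mathsf C)\mathsf P=e^{-\mathsf A_k}\,\mathsf I_k\,e^{\mathsf A_{k+1}}$. The recursion now telescopes to
\begin{equation}\label{tele}
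G_k\circ e^{-\mathsf A_k}=G_0\circ e^{-\mathsf W}\circ\mathsf I_0\cdots\mathsf I_{k-1}.
\end{equation}

Apply \eqref{tele} to $\tau\in\bD$, and take the coefficient of $x^\kappa$ with $k=\ell(\kappa)$. For $\alpha\neq0$ the space $M_k(\kappa-\alpha)$ is empty. So the left side is the coefficient of $x^\kappa$ in $G_k(\tau)$. By \eqref{sympull} it equals $k!\int_{[M^-_\mu(\kappa)]^\vir}\tau$.

On the right, $\mathsf I_0\cdots\mathsf I_{k-1}\tau=\tau\prod_{i=0}^{k-1}(\ch_0(V)-i)$. The term of $e^{-\mathsf W}$ containing $x^\alpha$ adds $\ell(\alpha)$ to $\ch_0(V)$, and it is integrated over $M_0(\kappa-\alpha)$. So $\ch_0(V)$ may be replaced by $\ell(\kappa)=k$. The right side is thus $k!$ times the coefficient of $x^\kappa$ in $\sZ^+_\mu(e^{-\mathsf W}\tau)$. This proves $\sZ_\mu^-=\sZ_\mu^+\circ e^{-\mathsf W}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\tau$ be neutral. Then $S_\alpha(y)(\tau e^\lambda)=e^{\lambda_{\beta,n}(y)}\tau e^\lambda$. So $\mathsf W$ multiplies $\tau e^\lambda$ by $\sum n_\beta\Theta_{-\beta,-n}$, where the sum is over the $(\beta,n)$ of slope $\mu$. This factor is itself neutral, so $e^{\mathsf W}$ multiplies $\tau e^\lambda$ by its exponential. Put
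\[
w_-=\sum_\beta n_\beta\sum_{n\geqslant1}\Theta_{-\beta,n},\qquad
w_+=\sum_\beta n_\beta\sum_{n\geqslant0}\Theta_{\beta,n}.
\]
For each $\Gamma_c$ there are finitely many walls. Crossing all walls $\mu<0$ on $X$ gives
\begin{equation}\label{left}
\sZ^-_{0,X}(\tau e^\lambda)=\sZ_X(\tau e^{\lambda+w_-}).
\end{equation}

Let $\Phi^*$ be the homomorphism from $\bD$ to the descendant algebra of $X'$ given by $\bE\mapsto\Phi\bE'$ and Grothendieck-Riemann-Roch. By Lemma \ref{perverse}, it intertwines $S_{(\beta,n)}(y)$ with $S_{(\cF\beta,n)}(y)$. Since $\Phi$ preserves the Euler pairing, it also takes $\ch(\cR_{(\beta,n)})$ to $\ch(\cR_{(\cF\beta,n)})$.

Near each singular point of $Y$, the map $p'$ is the composite of $p$ with an analytic involution which acts by $-1$ on the local class group \cite[\S2]{Ko}. Hence the Gopakumar-Vafa invariant of $X'$ in class $-\cF\beta$ is $n_\beta$. Crossing all walls $\mu\leqslant0$ on $X'$ therefore gives
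\begin{equation}\label{right}
\sZ^+_{0,X'}\big(\Phi^*(\tau e^\lambda)\big)=\sZ_{X'}\big(\Phi^*(\tau e^{\lambda+w_+})\big).
\end{equation}
By Lemma \ref{perverse}, the left side of \eqref{left} is $v^\delta$ times the left side of \eqref{right}.

Finally, replace $\tau$ by $\tau e^{-w_+}$, whose coefficients are neutral. This is legitimate for the following reason. Fix a monomial in the $t_{k,i}$. By Lemma \ref{bounded}, and because only finitely many $n_\beta$ are nonzero, each series involved has finitely many terms $v^\beta q^n$ with $n$ and $A\cdot\beta$ bounded above. We obtain
\begin{equation}\label{final}
v^\delta\,\sZ_{X'}\big(\Phi^*(\tau e^\lambda)\big)=\sZ_X\big(\tau e^{\lambda+w_--w_+}\big)
\end{equation}
for every neutral $\tau$. The case $\tau=1$ is the theorem.
\end{proof}

\section{Product formulae and virtual cycles}

\begin{proof}[Proof of Corollary \ref{product}]
If $\gamma$ is supported in $X^\circ$, then $\ch_k(\gamma)$ is neutral. Its value on $\Phi\bE'$ is $\ch_k(\cF\gamma)$, because $\Phi$ is the identity on $X^\circ$.

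The components of $\ch(\bT)$ are quadratic elements of $\bD$, and they are preserved by $\Phi$. The shift $S_\alpha(y)$ adds
\[
e^{y}\ch(\cR_\alpha^\vee)-e^{-y}\ch(\cR_\alpha)
\]
to $\ch(\bT)$. This is the Chern character of a class minus its dual, so it has no components $\ch_{2j}$. Hence the $\ch_{2j}(\bT)$ are neutral, and so are the Pontryagin classes.

Now set $\lambda=0$ in \eqref{final}. Then $\Theta_{\beta,n}$ becomes $(rn-L\cdot\beta)\log(1-(-1)^{rn-L\cdot\beta}v^\beta q^n)$, and the formula follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ke}]
For $r=1$ and $L=\cO_X$, Corollary \ref{product} reads
\[
\sZ_X(\tau)/\Pi(v)=\sZ_{X'}(\cF\tau)/\Pi(v^{-1}).
\]
Take $d=0$ and $\tau=1$. On the left, only $v^0$ and monomials $v^\beta$ with $A\cdot\beta>0$ occur. On the right, only $v^0$ and monomials with $A\cdot\beta<0$ occur. So both sides equal their coefficients of $v^0$, which are $\sZ_X^0$ and $\sZ^0_{X'}$. This gives the formulae for $\sZ_X^{cen}$ and $\sZ_{X'}^{cen}$. Substituting them into the displayed identity gives the remaining formula.
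\end{proof}

The flop formulae for BPS state counts in \cite[\S4]{Ke} are derived from the identities of Corollary \ref{ke} and the equality $K_X\cdot\beta=K_{X'}\cdot\cF\beta$. They therefore hold for every flop.

\begin{proof}[Proof of Theorem \ref{chow}]
We first extend $\eta$ to the stacks $\fM_\mu$. Embed $Y$ in a projective space by a multiple of $H$, and let $\mathbb G$ be the variety of pairs of hyperplanes. Let $\mathbb G^\circ$ be the open set of pairs whose intersection contains no singular point of $Y$. Its complement has codimension two.

Let $\bE$ be a family of admissible sheaves over $S$. On $S\times X^\circ$ it is the ideal sheaf of a flat family of subschemes of dimension at most one. Restrict $[\cO]-[\bE]$ to the intersection of two hyperplanes, in the derived sense, and take the determinant of cohomology. This is a line bundle on $S\times\mathbb G$. Over $S\times\mathbb G^\circ$ it has the canonical section of \cite{KM}, and this section extends uniquely to $S\times\mathbb G$. At each point of $S$, it is the Chow form of the closure in $Y$ of the corresponding $1$-cycle on $X^\circ$.

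We obtain a morphism from $\fM_\mu$ to the projective space of Chow forms, with image in $\mathrm{Chow}_d(Y)$. Its value at $E$ depends only on $E|_{X^\circ}$. So it is compatible with Lemma \ref{perverse}, and on $M_k(\kappa-\alpha)\times P_\alpha$ it depends only on the first factor. By the universal property of good quotients, it also factors through each of the quotients $N$ used in Section 4.

Proposition \ref{simple} with $\varphi=1$ is an identity in Chow groups. Hence \eqref{rec} holds for $\varphi=1$ with integration replaced by push-forward to $A_*(\mathrm{Chow}_d(Y))$. The operators in Step 3 of the proof of Proposition \ref{wall} preserve the subalgebra of elements of cohomological degree zero, and such elements act as constants on each moduli space. So that step applies without change to $\tau=1$. Thus \eqref{left} and \eqref{right} hold for the push-forwards of the virtual classes, with $\tau=1$ and $\lambda=0$. In this case $e^{w_-}=\Pi(v^{-1})$ and $e^{w_+}=\Pi(v)$, and Lemma \ref{perverse} completes the proof.
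\end{proof}

\end{document}
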